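# A positive proportion of the zeros of a GL(2) L-function are simple

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a holomorphic or Maass cuspidal newform of arbitrary weight, level and nebentypus. We prove unconditionally that a positive proportion of the zeros of $L(s,f)$ are simple and lie on the critical line. Previous unconditional results gave at most a small power of $T$ simple zeros up to height $T$. The main new tool is a triangular change of variables in Weil's quadratic form, which we combine with the large sieve and with Levinson's method.

## 1. Introduction

Let $f$ be a cuspidal newform, holomorphic or Maass, of any weight, level $q$ and nebentypus. Normalise $L(s)=L(s,f)$ so that its critical line is $\Re s=\frac12$. Up to vertical shifts, these are the $L$-functions of all unitary cuspidal automorphic representations of $\mathrm{GL}_2(\mathbb A_{\mathbb Q})$.

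Among the nontrivial zeros $\rho=\beta+i\gamma$ with $0<\gamma\le T$, let

- $N(T)\sim \frac T\pi\log T$ count all zeros, with multiplicity;
- $N_0^s(T)$ count the simple zeros with $\beta=\frac12$;
- $N_{\rm odd}(T)$ count the distinct zeros of odd multiplicity with $\beta=\frac12$;
- $D(T)$ count the distinct zeros with $\beta\ge\frac12$.

### Previous results

In degree one, Levinson's method [Le] gives a positive proportion of simple zeros. Alpöge and Furman [AF] recently obtained more than two thirds; see also Lamzouri [La].

In degree two, a positive proportion of the zeros lie on the critical line by work of Hafner [Ha], Bernard [Be] and Andersen–Thorner [AT]. The last paper obtains $6.96\%$ for trivial nebentypus. Farmer [Fa] showed at level one that a positive proportion of the zeros have multiplicity at most three. Much less was known about simple zeros.

- Conrey and Ghosh [CG] found $\Omega(T^{1/6-\varepsilon})$ simple zeros for Ramanujan's $\Delta$.
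- Booker [Bo] proved that every holomorphic newform has infinitely many. Booker, Cho and Kim [BCK] treated Maass forms, and Booker, Milinovich and Ng [BMN] gave quantitative versions.
- De Faveri [dF] obtained $\Omega(T^{2/27-\varepsilon})$ for every holomorphic newform, and $\Omega(T^{1/5-\varepsilon})$ at level one.
- Pearce-Crump [PC] improved $2/27$ to $4/35$.

Under the generalised Riemann hypothesis (GRH), Milinovich and Ng [MN] obtained $\gg T(\log T)^{-\varepsilon}$ simple zeros. Also under GRH, Gonçalves, de Laat and Leijenhorst [GLL] obtained a positive proportion of zeros of multiplicity at most two. A positive proportion of simple zeros is known on average over twists [CKLT]. To my knowledge it was not known for any single $f$, even under GRH.

### New results

**Theorem 1.** *For every cuspidal newform $f$,*
$$\liminf_{T\to\infty}\frac{N_0^s(T)}{N(T)}>\frac1{200}.$$
*If $f$ has trivial nebentypus, the lower limit exceeds $\frac1{76}$.*

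Thus the number of simple zeros has the conjectured order of magnitude $T\log T$. The second bound applies to $\Delta$ and to every elliptic curve over $\mathbb Q$.

Theorem 1 follows from two estimates, neither of which produces a simple zero by itself. Put
$$\delta=\sum_{k\ge1}\frac{k!}{4^k(2k+1)!}=\frac1{24}+\frac1{960}+\frac1{53760}+\cdots<0.04273 .$$

**Theorem 2.** $\displaystyle\liminf_{T\to\infty} D(T)/N(T)\ge (1-\delta)/2>0.4786$.

**Theorem 3.** *Let $\nu_f=25/128$ if $f$ has trivial nebentypus, and $\nu_f=25/167$ otherwise. Then*
$$\liminf_{T\to\infty} N_{\rm odd}(T)/N(T)\ge0.3539\,\nu_f.$$

*Proof of Theorem 1.* In the range $0<\gamma\le T$, let $n_m$ be the number of distinct zeros of multiplicity $m$ on the critical line. Let $n_+$ be the number of distinct zeros to its right. The zeros are symmetric about the line, so
$$N(T)\ge\sum_m mn_m+2n_+,\qquad D(T)=\sum_m n_m+n_+ .$$
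Therefore
$$2D(T)-N(T)+N_{\rm odd}(T)\le\sum_m\bigl(2-m+\mathbf 1_{m\text{ odd}}\bigr)n_m\le 2n_1=2N_0^s(T).$$
By Theorems 2 and 3, the lower limit in Theorem 1 is at least $\frac12(0.3539\,\nu_f-0.04273)$. This exceeds $0.01319>\frac1{76}$ for $\nu_f=25/128$, and exceeds $0.00512>\frac1{200}$ for $\nu_f=25/167$. ∎

### The method and its sources

Theorem 2 is the main new ingredient. From [AF] we take the principle that a distinct zero on the line, or a symmetric pair off it, contributes at most one positive direction to Weil's Hermitian form.

In degree two, the first two moments of that form give only about $0.462$ for $D/N$. This is the constant $1/C_{1/2}$ of [Wa]. The argument above needs more than $0.465$, even for trivial nebentypus.

We instead transform Weil's form into $\|\psi\|^2-\|\mathsf S\psi\|^2$, where $\mathsf S$ is built from a Dirichlet polynomial of length less than $T$. This is an arithmetic version of the classical Cayley transform between the Carathéodory and Schur coefficient problems. The large sieve then shows that $\mathsf S$ is a strict contraction on a subspace of more than $95\%$ of the full dimension.

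Theorem 3 is Levinson's method in Conrey's form [Co], arranged so that it counts sign changes. The benefit of a step-like auxiliary function for short mollifiers was found in [CFKLT]; compare the computations in [AT]. For trivial nebentypus we quote the required mean value theorem from [AT]. For general nebentypus we prove it in Section 5 from the shifted convolution theorem of Blomer and Harcos [BH].

## 2. Standard facts

Implied constants may depend on $f$ and on parameters declared fixed. We write $s=\sigma+it$ and
$$\mathcal L=2\log T .$$
A general reference for this section is [IK, Chapters 5 and 7].

For $\sigma>1$ we have absolutely convergent expansions
$$L(s)=\sum_n\frac{\lambda(n)}{n^s}=\prod_p\prod_{j=1}^2\Bigl(1-\frac{\alpha_{p,j}}{p^s}\Bigr)^{-1},\qquad \frac1{L(s)}=\sum_n\frac{\mu_f(n)}{n^s},\qquad -\frac{L'}{L}(s)=\sum_n\frac{\Lambda_f(n)}{n^s}.$$

**Functional equation.** There is a factor $H(s)=\epsilon\, q^{s/2}\Gamma_{\mathbb R}(s+\mu_1)\Gamma_{\mathbb R}(s+\mu_2)$, with $|\epsilon|=1$, such that $\xi=HL$ is entire of order one and
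$$\xi(s)=\overline{\xi(1-\bar s)}.$$
The nontrivial zeros are the zeros of $\xi$. They satisfy $0\le\beta\le1$, and $O(\log(|t|+2))$ of them have $|\gamma-t|\le1$. The function $L$ has polynomial growth in vertical strips. With $\vartheta=7/64$, we have $|\alpha_{p,j}|\le p^{\vartheta}$ and $\Re\mu_j\ge-\vartheta$ by [KS].

**Rankin–Selberg theory.** Let
$$Z(s)=\prod_{p\nmid q}\prod_{i,j}\bigl(1-\alpha_{p,i}\overline{\alpha_{p,j}}\,p^{-s}\bigr)^{-1}.$$
The Dirichlet series of $\log Z$ has nonnegative coefficients and converges for $\sigma>1$. The function $Z$ continues to $\sigma>\frac12$ with polynomial growth, and its only pole there is a simple one at $s=1$. In particular
$$|Z(s)|^{\pm1}\le Z(\sigma)\ll 1+(\sigma-1)^{-1}\qquad(\sigma>1).\tag{2.1}$$

Let $\Lambda$ be the von Mangoldt function. Put $A(n)=|\Lambda_f(n)|^2/(n\Lambda(n))$ on prime powers, and $A(n)=0$ otherwise. Then $-Z'/Z(s)=\sum_{(n,q)=1}A(n)n^{1-s}$. The bound on $\alpha_{p,j}$ and Karamata's Tauberian theorem give
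$$\sum_{j\ge1}A(p^j)\ll1\ \text{ uniformly in }p,\qquad \sum_{n\le y}A(n)\sim\log y .\tag{2.2}$$

**Explicit formula.** For $\varphi\in C_c^2(\mathbb R)$ put
$$\Phi(s)=\int\varphi(u)e^{-(s-1/2)u}\,du,\qquad W(\varphi)=\sum_\rho\Phi(\rho)\overline{\Phi(1-\bar\rho)},$$
where zeros are counted with multiplicity. Weil's formula states that
$$W(\varphi)=\frac1{2\pi}\int|\Phi(\tfrac12+it)|^2\,\Omega(t)\,dt-2\Re\sum_n\frac{\Lambda_f(n)}{\sqrt n}\int\varphi(u-\log n)\overline{\varphi(u)}\,du ,\tag{2.3}$$
where $\Omega(t)=2\Re\frac{H'}{H}(\frac12+it)=2\log(|t|+2)+O(1)$.

**Large sieve.** Suppose that the real numbers $\theta_n$ are $\Delta$-spaced modulo one, and that $j$ runs over $J$ consecutive integers. Then for all complex $z_n$,
$$\sum_j\Bigl|\sum_n z_ne^{2\pi ij\theta_n}\Bigr|^2\le(J+\Delta^{-1})\sum_n|z_n|^2 .\tag{2.4}$$

## 3. Proof of Theorem 2

Let $T$ be large, and put $X=T/\log T$ and $x=\log X$. Thus $x\le\mathcal L/2$ and $x\sim\mathcal L/2$. We work in $L^2[0,x]$ and extend functions by zero outside $[0,x]$.

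### 3.1. The change of variables

Define operators on $L^2[0,x]$ by
$$(\mathsf T_n\varphi)(u)=n^{-1/2}\varphi(u-\log n)\quad(0\le u\le x),\qquad \mathsf Y=\frac1{\mathcal L}\sum_{n\ge2}\Lambda_f(n)\mathsf T_n .$$
For $\varphi$ supported in $[0,x]$, the last term in (2.3) is $-2\mathcal L\,\Re\langle\mathsf Y\varphi,\varphi\rangle$.

We have $\mathsf T_m\mathsf T_n=\mathsf T_{mn}$, and $\mathsf T_n=0$ for $n\ge X$. Hence $\mathsf Y$ is nilpotent. Put
$$\mathsf S=\sum_{k\ge1}\mathsf Y^k=\sum_{2\le n<X}r(n)\mathsf T_n,\qquad r=\sum_{k\ge1}r_k,\qquad r_k=\mathcal L^{-k}\Lambda_f^{*k},$$
where $*k$ denotes $k$-fold Dirichlet convolution.

If $\varphi=(1+\mathsf S)\psi$, then $(1-\mathsf Y)\varphi=\psi$ and $\mathsf Y\varphi=\mathsf S\psi$. Completing the square gives the exact identity
$$\|\varphi\|^2-2\Re\langle \mathsf Y\varphi,\varphi\rangle=\|\psi\|^2-\|\mathsf S\psi\|^2 .\tag{3.1}$$

### 3.2. The size of $\mathsf S$

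**Lemma 4.** *We have $\sum_{2\le n<X}|r(n)|^2/n\ll1$, and*
$$\|r\|_*^2:=\sum_{2\le n<X}\frac{|r(n)|^2}{n}\Bigl(1-\frac{\log n}{x}\Bigr)\le\delta+o(1).$$

*Proof.* Induction using $\sum_{d\mid n}\Lambda(d)=\log n$ gives $\Lambda^{*k}(n)\le(\log n)^k$. By Cauchy–Schwarz, for $n<X$,
$$\frac{|\Lambda_f^{*k}(n)|^2}{n}\le\Lambda^{*k}(n)\,A^{*k}(n)\le x^kA^{*k}(n).\tag{3.2}$$
For large $T$ we have $\sum_{n<X}A(n)\le2x$. So, uniformly in $k$,
$$\sum_{n<X}\frac{|r_k(n)|^2}{n}\le\Bigl(\frac{2x^2}{\mathcal L^2}\Bigr)^k\le2^{-k}.$$
The first assertion follows from the triangle inequality. We also obtain
$$\Bigl\|\sum_{k>k_0}r_k\Bigr\|_*\ll2^{-k_0/2}.\tag{3.3}$$

Now fix $k$. Let $\omega(n)$ be the number of distinct prime factors of $n$. Write $r_k=r_k'+r_k''$, where $r_k'$ is supported on $\omega(n)=k$ and $r_k''$ on $\omega(n)<k$.

If $\omega(n)<k$, every factorisation of $n$ into $k$ prime powers contains two powers of the same prime. Thus $r_1''=0$. For $k\ge2$, (3.2) and (2.2) give
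$$\|r_k''\|_*^2\ll_k \mathcal L^{-2k}\,x^k\,x^{k-2}\sum_p\Bigl(\sum_{p^j<X}A(p^j)\Bigr)^2\ll_k\frac1x .$$

If $\omega(n)=k$, the factorisation $n=n_1\cdots n_k$ into prime powers is unique up to order, and $\Lambda_f^{*k}(n)=k!\prod_i\Lambda_f(n_i)$. Since $\Lambda(n_i)\le\log n_i$,
$$\|r_k'\|_*^2\le\frac{k!}{\mathcal L^{2k}}\sum_{n_1,\dots,n_k}\Bigl(1-\frac{\log(n_1\cdots n_k)}x\Bigr)_+\prod_{i=1}^kA(n_i)\log n_i .$$
By (2.2), the measure on $[0,1]$ with mass $A(n)/x$ at $(\log n)/x$ converges weakly to Lebesgue measure. The right side therefore tends to
$$\frac{k!}{4^k}\int_{[0,1]^k}y_1\cdots y_k\,(1-y_1-\dots-y_k)_+\,dy=\frac{k!}{4^k(2k+1)!},$$
by Dirichlet's integral.

The functions $r_k'$ have disjoint supports. Together with (3.3), this gives $\limsup\|r\|_*\le\sqrt\delta+O(2^{-k_0/2})$. Let $k_0\to\infty$. ∎

Let $E\subset L^2[0,x]$ be the span of the orthonormal functions
$$e_j(u)=x^{-1/2}e^{i\tau_ju},\qquad \tau_j=\frac{2\pi j}{x}\in[T+X,\,2T-X],\quad j\in\mathbb Z .$$
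Its dimension $J$ satisfies
$$J\sim\frac{T\log T}{2\pi}\sim\frac{N(2T)-N(T)}2.\tag{3.4}$$

**Lemma 5.** *Fix $0<\varepsilon<\frac12$. There is a subspace $E_1\subset E$ with*
$$\dim E_1\ge\Bigl(1-\frac{\delta}{1-\varepsilon}-o(1)\Bigr)J$$
*such that $\|\mathsf S\psi\|^2\le(1-\varepsilon)\|\psi\|^2$ for all $\psi\in E_1$.*

*Proof.* The points $(\log n)/x$ with $2\le n<X$ are $(xX)^{-1}$-spaced modulo one, and $xX=o(J)$. By (2.4) and Lemma 4,
$$\sum_j\|\mathsf Se_j\|^2=\frac1x\int_0^x\sum_j\Bigl|\sum_{2\le n<e^u}\frac{r(n)}{\sqrt n}\,n^{-i\tau_j}\Bigr|^2du\le(J+xX)\|r\|_*^2\le(\delta+o(1))J .$$
The left side is the trace of the nonnegative Hermitian form $\|\mathsf S\psi\|^2$ on $E$. So at most $(\delta+o(1))J/(1-\varepsilon)$ of its eigenvalues exceed $1-\varepsilon$. Let $E_1$ be the sum of the remaining eigenspaces. ∎

### 3.3. Localisation

Put $K=\lceil\log^3T\rceil$ and $t_0=3T/2$.

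**Lemma 6.** *There is a subspace $E_2\subset E$ of codimension at most $2K+2$ with the following property. If $\psi\in E_2$, then $\varphi=(1+\mathsf S)\psi$, extended by zero, lies in $C_c^K(\mathbb R)$, and*
$$\Phi(\sigma+it)\ll\frac{\|\psi\|}{|t-t_0|^2}\qquad(0\le\sigma\le1,\ |t-t_0|\ge T/2).$$

*Proof.* First impose $\psi^{(j)}(0)=0$ for $0\le j\le K$. Then each $\mathsf T_n\psi$ lies in $C^K[0,x]$. Its derivatives of order $j\le K$ are $\mathsf T_n\psi^{(j)}$, and they vanish at $0$.

Next impose $\varphi^{(j)}(x)=0$ for $0\le j\le K$. These are also linear conditions on $\psi$. Together the two sets of conditions ensure that $\varphi\in C_c^K(\mathbb R)$.

Let $\mathcal D=d/du-it_0$. Then $\mathcal D^K\varphi=(1+\mathsf S)\mathcal D^K\psi$. By the definition of $E$,
$$\|\mathcal D^K\psi\|\le(T/2-X)^K\|\psi\|.$$
Lemma 4 and Cauchy–Schwarz give $\|1+\mathsf S\|\le1+\sum_{2\le n<X}|r(n)|n^{-1/2}\ll X^{1/2}$.

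Integration by parts gives
$$(s-\tfrac12-it_0)^K\,\Phi(s)=\int_0^x(\mathcal D^K\varphi)(u)\,e^{-(s-1/2)u}\,du .$$
Hence, for $0\le\sigma\le1$,
$$\Phi(s)\ll x^{1/2}X\Bigl(1-\frac2{\log T}\Bigr)^K\Bigl(\frac{T}{2|t-t_0|}\Bigr)^K\|\psi\|,$$
with a constant independent of $K$. For $|t-t_0|\ge T/2$ this is $\ll T^3e^{-2\log^2T}|t-t_0|^{-2}\|\psi\|$, which proves the lemma. ∎

### 3.4. Conclusion

Let $\psi\in E_1\cap E_2$ and $\varphi=(1+\mathsf S)\psi$, so that $\|\varphi\|\le2\|\psi\|$.

On $[T,2T]$ we have $\Omega(t)=\mathcal L+O(1)$, and outside this interval Lemma 6 applies. By Plancherel's theorem, the first term of (2.3) is therefore $\mathcal L\|\varphi\|^2+O(\|\psi\|^2)$. By (3.1) and Lemma 5,
$$W(\varphi)=\mathcal L\bigl(\|\psi\|^2-\|\mathsf S\psi\|^2\bigr)+O(\|\psi\|^2)\ge(\varepsilon\mathcal L-O(1))\|\psi\|^2 .\tag{3.5}$$

Suppose that $\dim(E_1\cap E_2)>D(2T)-D(T)$. Then we may choose $\psi\neq0$ so that $\Phi(\rho)=0$ at every zero with $\beta\ge\frac12$ and $T<\gamma\le2T$.

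The zeros $\rho$ and $1-\bar\rho$ have the same ordinate, and at least one of them has real part at least $\frac12$. So every term of $W(\varphi)$ with $T<\gamma\le2T$ vanishes. By Lemma 6, the remaining terms give
$$W(\varphi)\ll\|\psi\|^2\sum_{|\gamma-t_0|\ge T/2}|\gamma-t_0|^{-4}\ll\|\psi\|^2 .$$
This contradicts (3.5) for large $T$. Hence
$$D(2T)-D(T)\ge\Bigl(1-\frac\delta{1-\varepsilon}-o(1)\Bigr)J-2K-2 .$$
Use (3.4), sum over dyadic intervals, and let $\varepsilon\to0$. This proves Theorem 2. ∎

## 4. Proof of Theorem 3

### 4.1. The mean value

Fix $R,\nu>0$, a real polynomial $Q$ with $Q(0)=1$, and a real function $P$ on $[0,1]$ with $P(0)=0$ and $P(1)=1$. Put $\sigma_0=\frac12-R/\mathcal L$ and
$$V(s)=Q\Bigl(-\frac1{\mathcal L}\frac d{ds}\Bigr)L(s),\qquad M(s)=\sum_{n\le T^\nu}\frac{\mu_f(n)}{n^{s+1/2-\sigma_0}}\,P\Bigl(1-\frac{\log n}{\nu\log T}\Bigr).$$
With $w(y)=e^{Ry}Q(y)$, define
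$$c=\frac{1+w(1)^2}2+\frac2\nu\int_0^1P'^2\int_0^1w^2+\frac\nu2\int_0^1P^2\int_0^1w'^2 .\tag{4.1}$$

**Proposition 7.** *Assume one of the following.*

*(a) The nebentypus is trivial, $\nu<25/128$, and $P$ is a polynomial.*

*(b) The nebentypus is arbitrary, $\nu<25/167$, and $P\in C^\infty[0,1]$ vanishes near $0$.*

*Then for every fixed $\eta\in(0,1)$,*
$$\int_{\eta T}^T|VM(\sigma_0+it)|^2\,dt\le(c+o(1))T .$$

Part (a) follows from [AT, Theorem 2.1], in which their $R$ is our $R/2$. That theorem states that for $\nu<\frac14-\frac\vartheta2=\frac{25}{128}$,
$$\lim_{T\to\infty}\frac1T\int_1^T|VM(\sigma_0+it)|^2dt=1+\frac2\nu\int_0^1\!\!\int_0^1\Bigl(P'(u)w(y)+\frac\nu2P(u)w'(y)\Bigr)^2du\,dy .$$
Expanding the square gives (4.1). Part (b) is proved in Section 5.

### 4.2. Levinson's method counts sign changes

**Lemma 8.** *Under the hypotheses of Proposition 7, suppose also that $Q(y)+Q(1-y)$ is a nonzero constant. Then*
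$$\liminf_{T\to\infty}\frac{N_{\rm odd}(T)}{N(T)}\ge1-\frac{\log c}{R}.$$

*Proof.* Put
$$G(s)=Q\Bigl(\frac12-\frac1{\mathcal L}\frac d{ds}\Bigr)\xi(s),\qquad U=G/H .$$
The polynomial $Q(\frac12-y)-Q(\frac12)$ is odd, and $Q(\frac12)\ne0$. On the critical line $\xi$ is real and its derivatives of odd order are purely imaginary. Hence
$$\Re\, G(\tfrac12+it)=Q(\tfrac12)\,\xi(\tfrac12+it).\tag{4.2}$$

*Step 1: comparing $U$ with $V$.* Fix $\eta\in(0,1)$. For bounded $\sigma$ and $t\asymp T$, Stirling's formula gives $\mathcal L^{-j}H^{(j)}/H=2^{-j}+O(1/\mathcal L)$. By Leibniz's rule,
$$U(s)=V(s)+O\Bigl(\frac1{\mathcal L}\sum_{j\le\deg Q}\mathcal L^{-j}|L^{(j)}(s)|\Bigr).\tag{4.3}$$
Apply Proposition 7 with $Q$ replaced by $1$ and by $1+y^j$ for $j\ge1$. This shows that each $\mathcal L^{-j}L^{(j)}M$ has bounded mean square on $\sigma=\sigma_0$, $\eta T\le t\le T$. Therefore
$$\int_{\eta T}^T|UM(\sigma_0+it)|^2dt\le(c+o(1))T .\tag{4.4}$$

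Both $V$ and $M$ are Dirichlet series with first coefficient $1$ and $n$-th coefficient $O(n)$, uniformly in $T$. Fix $\sigma_1$ so large that both are within $\frac1{10}$ of $1$ for $\sigma\ge\sigma_1$.

In that half-plane $\log(VM)\ll2^{-\sigma}$. By Cauchy's theorem, its integral along any segment of $\sigma=\sigma_1$ is $O(1)$. By (4.3), the integral of $\log|UM(\sigma_1+it)|$ over any subinterval of $[\eta T,T]$ is $O(T/\mathcal L)$.

Choose $T_1\in[\eta T,\eta T+1]$ and $T_2\in[T-1,T]$ that are not ordinates of zeros of $UM$. The functions $U$ and $UM$ are $O(T^{O(1)})$ on discs of fixed radius about $\sigma_1+iT_j$, and have real part at least $\frac12$ at the centres. By the usual application of Jensen's formula [Ti, §9.4], their arguments are $O(\log T)$ on the segments $[\sigma_0,\sigma_1]+iT_j$.

*Step 2: counting zeros of $U$.* In the range $T_1<t<T_2$, let $N_=$ and $N_>$ count the zeros of $U$ with $\sigma=\frac12$ and with $\frac12<\sigma<\sigma_1$, with multiplicity. Apply Littlewood's lemma to $UM$, then use concavity of the logarithm and (4.4). This gives
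$$\frac{2\pi R}{\mathcal L}(N_=+N_>)\le\int_{T_1}^{T_2}\log|UM(\sigma_0+it)|\,dt+o(T)\le\frac{(1-\eta)T}2\log\frac c{1-\eta}+o(T).\tag{4.5}$$

*Step 3: counting sign changes.* Write $G(\frac12+it)=\Pi(t)g(t)$ on $[T_1,T_2]$. Here $\Pi$ is a real polynomial of degree $N_=$, and $g$ is analytic and nonvanishing.

Apply the argument principle to $U$ on $[\frac12,\sigma_1]\times[T_1,T_2]$, indenting into the rectangle around the zeros on its left side. An indentation around a zero of order $k$ contributes $-\pi k$ in the limit. So the change of argument of $g$ from $T_1$ to $T_2$ is
$$\Delta\arg g=\Delta\arg H(\tfrac12+it)-2\pi N_>-\pi N_=+O(\log T).$$
By Stirling's formula, $\Delta\arg H(\frac12+it)\sim\pi(1-\eta)N(T)$.

The function $\Re g$ changes sign between any two points where $\arg g$ takes consecutive values in $\pi\mathbb Z$. It therefore has at least $\pi^{-1}\Delta\arg g-2$ distinct zeros of odd order. At most $N_=$ of these are roots of $\Pi$. By (4.2), each of the others is a zero of $\xi(\frac12+it)$ of odd order. Thus
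$$N_{\rm odd}(T)\ge(1-\eta-o(1))N(T)-2(N_=+N_>).$$
Insert (4.5), use $N(T)\sim T\mathcal L/2\pi$, and let $\eta\to0$. ∎

### 4.3. Choice of parameters

Let $0<\nu<\nu_f$ and $R=2/\nu$, so that $R>10$. Consider
$$P_*(y)=y,\qquad Q_*(y)=\frac{1+e^{-3R/2}}{1+e^{3R(y-1/2)}} .$$
We have $Q_*(0)=1$, and $Q_*(y)+Q_*(1-y)$ is a nonzero constant.

Approximate $Q_*(y)-Q_*(\frac12)$ in $C^1[0,1]$ by odd polynomials in $y-\frac12$, add back $Q_*(\frac12)$, and rescale to have value $1$ at $0$. This shows that $Q_*$ is a $C^1$ limit of polynomials allowed in Lemma 8.

The function $P_*$ is allowed in case (a). In case (b) it is a limit of allowed functions in the Sobolev space $H^1[0,1]$. Since (4.1) is continuous in these norms, the conclusion of Lemma 8 holds with $c$ computed from $P_*$ and $Q_*$.

Put $v(z)=e^z/(1+e^{3z})$. Then
$$w(y)=(1+e^{-3R/2})\,e^{R/2}\,v\bigl(R(y-\tfrac12)\bigr),\qquad w(1)=e^{-R/2}.$$
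Hence
$$c\le1+(1+e^{-3R/2})^2e^R\int_{\mathbb R}\Bigl(v^2+\frac{v'^2}3\Bigr).$$
The substitution $y=e^{3z}$ turns the integrals into beta integrals:
$$\int_{\mathbb R} v^2=\frac13\int_0^\infty\frac{y^{-1/3}}{(1+y)^2}\,dy=\frac{2\pi}{9\sqrt3},\qquad \int_{\mathbb R} v'^2=\frac13\int_0^\infty\frac{y^{-1/3}(1-2y)^2}{(1+y)^4}\,dy=\frac{4\pi}{27\sqrt3}.$$
So $\int(v^2+v'^2/3)=22\pi/(81\sqrt3)<0.49264$. Since $R>10$, we get $c<0.4927\,e^R$, and therefore
$$1-\frac{\log c}R>\frac{0.7078}{R}=0.3539\,\nu .$$
Letting $\nu\to\nu_f$ proves Theorem 3. ∎

For trivial nebentypus, the proof of Theorem 1 is now complete.

## 5. Proof of Proposition 7(b)

We follow the scheme of Young [Yo], Bernard [Be] and Andersen–Thorner [AT]. The smooth cutoff in the mollifier, a device familiar from sieve theory, removes the need for a zero-free region. In this section $\varepsilon>0$ is arbitrarily small, and $\alpha,\beta$ denote complex shifts.

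### 5.1. The shifted convolution bound

**Lemma 9** (Blomer–Harcos). *There is an absolute constant $B$ with the following property. Let $a,b\ge1$ and $h\ne0$ be integers, let $Y\ge1$, and let $W_1,W_2$ be smooth functions supported in $[\frac14,4]$. Then*
$$\sum_{am-bn=h}\frac{\lambda(m)\overline{\lambda(n)}}{\sqrt{mn}}\,W_1\Bigl(\frac{am}Y\Bigr)\overline{W_2\Bigl(\frac{bn}Y\Bigr)}\ll_\varepsilon(h,ab)\,(ab)^{1/2}\,Y^{-1/2+\vartheta}(abY)^\varepsilon\,\|W_1\|_{C^B}\|W_2\|_{C^B}.$$

*Proof.* We may assume $|h|\le4Y$. Theorem 2 of [BH] applies to two cuspidal representations with the same unitary central character. We take both to be the representation of $f$. The theorem expresses the sum as
$$\int\sum_d\frac{\lambda_\varpi^{(d)}(h)}{\sqrt{|h|}}\,W_{\varpi,d}\Bigl(\frac hY\Bigr)\,d\varpi .$$
Here $\varpi$ runs over the cuspidal and Eisenstein spectrum of level $q[a,b]$ and trivial central character, and $d$ divides $q[a,b]$.

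The coefficients satisfy $\lambda_\varpi^{(d)}(h)\ll(d,h)|h|^{\vartheta}(ab|h|)^\varepsilon$. By [BH, Remark 12],
$$\int\sum_d|W_{\varpi,d}(y)|\,d\varpi\ll(ab)^{1/2+\varepsilon}|y|^{1/2-\vartheta-\varepsilon}\,\|W_1\|_{C^B}\|W_2\|_{C^B}.$$
These estimates are also recorded in classical notation in [AT, §5]. Multiplying them proves the lemma. ∎

### 5.2. Reduction to a shifted moment

Choose a real $F\in C_c^\infty(\mathbb R)$ with $F(y)=P(1-2y/\nu)$ for $0\le y\le\nu/2$ and $F(y)=0$ for $y\ge\nu/2$. Then $F(0)=1$ and
$$M(\sigma_0+it)=\sum_a\frac{\mu_f(a)}{a^{1/2+it}}\,F\Bigl(\frac{\log a}{\mathcal L}\Bigr).$$
Fix $\chi\in C_c^\infty(0,\infty)$ with $\chi\ge\mathbf 1_{[\eta,1]}$ and $\int\chi=1$. Write $\tilde L(s)=\overline{L(\bar s)}$ and $\tilde H(s)=\overline{H(\bar s)}$.

For $|\alpha+R|\le R/2$ and $|\beta+R|\le R/2$, put $u=\alpha/\mathcal L$, $v=\beta/\mathcal L$ and
$$I(\alpha,\beta)=\frac1T\int\chi\Bigl(\frac tT\Bigr)L(\tfrac12+u+it)\,\tilde L(\tfrac12+v-it)\,|M(\sigma_0+it)|^2\,dt .$$
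Note that $|\alpha+\beta|\ge R$. We shall prove that, uniformly in $\alpha$ and $\beta$,
$$I(\alpha,\beta)=\frac{1+e^{-\alpha-\beta}}2+\Theta\int_0^1e^{-(\alpha+\beta)y}\,dy+o(1),\tag{5.1}$$
where
$$\Theta=\int_0^\infty\bigl(F'^2+\alpha\beta F^2\bigr)=\frac2\nu\int_0^1P'^2+\alpha\beta\,\frac\nu2\int_0^1P^2 .$$

This implies Proposition 7(b). Indeed, Cauchy's formula lets us apply $Q(-\partial_\alpha)Q(-\partial_\beta)$ to (5.1) at $\alpha=\beta=-R$. The left side becomes
$$\frac1T\int\chi(t/T)\,|VM(\sigma_0+it)|^2\,dt.$$
On the right, $e^{-\alpha y}$ becomes $w(y)$ and $\alpha e^{-\alpha y}$ becomes $-w'(y)$, and likewise for $\beta$. The result is $c+o(1)$.

### 5.3. The approximate functional equation

Put
$$\mathcal H_t(u,v)=H(\tfrac12+u+it)\,\tilde H(\tfrac12+v-it),\qquad \kappa(s)=e^{s^2}\Bigl(1-\frac{4s^2}{(u+v)^2}\Bigr).$$
The product $\mathcal H_t(u,v)L(\frac12+u+it)\tilde L(\frac12+v-it)$ is invariant under $(u,v)\mapsto(-v,-u)$. The function $\kappa$ is even with $\kappa(0)=1$. The usual contour shift therefore gives
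$$L(\tfrac12+u+it)\tilde L(\tfrac12+v-it)=\sum_{(u',v')}\ \sum_{m,n}\frac{\lambda(m)\overline{\lambda(n)}}{m^{1/2+u'}n^{1/2+v'}}\Bigl(\frac nm\Bigr)^{it}\Upsilon_{u',v'}(mn,t).\tag{5.2}$$
Here $(u',v')$ takes the two values $(u,v)$ and $(-v,-u)$, and
$$\Upsilon_{u',v'}(y,t)=\frac1{2\pi i}\int_{(1)}\frac{\mathcal H_t(u'+s,v'+s)}{\mathcal H_t(u,v)}\,y^{-s}\kappa(s)\frac{ds}s .$$

Let $t\asymp T$, and let $\Re s\ge-\frac14$ be bounded. By Stirling's formula, the quotient of gamma factors is $\ll T^{2\Re s}e^{O(|s|)}$, and so is its image under $t^j\partial_t^j$ for fixed $j$. At $s=0$ the quotient equals $1$ for the first value of $(u',v')$, and $e^{-\alpha-\beta}+o(1)$ for the second.

Moving the contour within $\Re s>0$ gives, for $y\gg1$ and all fixed $j,k,C$,
$$y^kt^j\,\partial_y^k\partial_t^j\,\Upsilon_{u',v'}(y,t)\ll T^\varepsilon(1+y/T^2)^{-C}.\tag{5.3}$$

Insert (5.2) into $I(\alpha,\beta)$ and expand $|M|^2$ as a sum over $a,b\le T^\nu$. The oscillating factor is $(bn/am)^{it}$. We separate the terms with $am\ne bn$ from those with $am=bn$.

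### 5.4. The off-diagonal terms

Fix $a,b$ and $(u',v')$. We must bound
$$\mathcal O_{a,b}=\sum_{am\ne bn}\frac{\lambda(m)\overline{\lambda(n)}}{m^{1/2+u'}n^{1/2+v'}}\cdot\frac1T\int\chi\Bigl(\frac tT\Bigr)\Bigl(\frac{bn}{am}\Bigr)^{it}\Upsilon_{u',v'}(mn,t)\,dt .$$
Use a smooth dyadic partition of unity to restrict to $am\in[Y,2Y]$, and put $h=am-bn$.

By (5.3) and repeated integration by parts in $t$, the terms with $|h|>YT^{-1+\varepsilon}$ contribute $O(T^{-10})$ in total. By (5.3), the same holds for the remaining terms with $Y>T^{1+\nu+\varepsilon}$.

For each surviving pair $(Y,h)$, substitute $am=Yz$ and $bn=Yz-h$ in the weight multiplying $\lambda(m)\overline{\lambda(n)}/\sqrt{mn}$. The weight becomes a function $W_1(z)$ supported in $[1,2]$.

Each $z$-derivative of the phase $t\log(1-h/(Yz))$ is $\ll T|h|/Y\le T^{\varepsilon}$. With (5.3), this gives $\|W_1\|_{C^B}\ll T^{O(\varepsilon)}$. Take $W_2$ to be a fixed function equal to $1$ on $[\frac12,3]$.

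Now apply Lemma 9 and the bound $\sum_{0<|h|\le y}(h,ab)\ll y(ab)^\varepsilon$. We obtain
$$\mathcal O_{a,b}\ll T^{O(\varepsilon)}\max_{Y\le T^{1+\nu+\varepsilon}}\frac YT\,(ab)^{1/2}Y^{-1/2+\vartheta}\ll(ab)^{1/2}\,T^{-1+(1+\nu)(1/2+\vartheta)+O(\varepsilon)} .$$
Since $\sum_{a\le T^\nu}|\mu_f(a)|\ll T^{\nu+\varepsilon}$, the off-diagonal terms contribute
$$\ll T^{-1+2\nu+(1+\nu)(1/2+\vartheta)+O(\varepsilon)}$$
to $I(\alpha,\beta)$. This is $o(1)$ because $\nu<\frac{1-2\vartheta}{5+2\vartheta}=\frac{25}{167}$.

### 5.5. The diagonal terms

For variables with positive real parts, define
$$\mathcal Z(s_1,s_2,s_3,s_4)=\sum_{am=bn}\frac{\lambda(m)\overline{\lambda(n)}\,\mu_f(a)\overline{\mu_f(b)}}{m^{1/2+s_1}n^{1/2+s_2}a^{1/2+s_3}b^{1/2+s_4}} .$$
Put $\eta_0=1/100$. When all $\Re s_j\ge-\eta_0$, the Euler factor of $\mathcal Z$ at $p$ is
$$1+\frac{|\lambda(p)|^2}{p}\bigl(p^{-s_1}-p^{-s_3}\bigr)\bigl(p^{-s_2}-p^{-s_4}\bigr)+O\bigl(p^{-2+4\vartheta+4\eta_0}\bigr).$$
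At the origin each Euler factor is exactly $1$, because $\mu_f$ is the Dirichlet inverse of $\lambda$. Comparing Euler factors gives
$$\mathcal Z=\frac{Z(1+s_1+s_2)\,Z(1+s_3+s_4)}{Z(1+s_1+s_4)\,Z(1+s_2+s_3)}\;\mathcal E(s_1,s_2,s_3,s_4),\tag{5.4}$$
where $\mathcal E$ is holomorphic and bounded for $\Re s_j>-\eta_0$, and $\mathcal E(0,0,0,0)=1$.

Let $\hat F(z)=\int F(y)e^{zy}\,dy$. Then $F(y)=\frac1{2\pi i}\int\hat F(z)e^{-zy}\,dz$ on any vertical line. For $\Re z>0$ and fixed $C$ we have $\hat F(z)\ll e^{\nu\Re z/2}|z|^{-C}$.

For given $t$ and $(u',v')$, the diagonal terms sum to
$$\frac1{(2\pi i)^3}\iiint\frac{\mathcal H_t(u'+s,v'+s)}{\mathcal H_t(u,v)}\,\mathcal Z\Bigl(u'+s,v'+s,\frac z{\mathcal L},\frac{z'}{\mathcal L}\Bigr)\hat F(z)\hat F(z')\,\frac{\kappa(s)}s\,dz\,dz'\,ds,$$
taken over $\Re s=1$ and $\Re z=\Re z'=\eta_0\mathcal L$.

Move $s$ to $\Re s=-\eta_0/2$. The arguments of the denominators in (5.4) stay to the right of $1$. The pole of $Z(1+u'+v'+2s)$ is cancelled by a zero of $\kappa$. So we cross only the pole at $s=0$. The new integral is $\ll\mathcal L^2T^{-\eta_0+2\nu\eta_0}=o(1)$.

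Write $(u',v')=(\alpha',\beta')/\mathcal L$. The residue at $s=0$ is $\mathcal H_t(u',v')/\mathcal H_t(u,v)$ times
$$\frac1{(2\pi i)^2}\iint\mathcal Z\Bigl(\frac{\alpha'}{\mathcal L},\frac{\beta'}{\mathcal L},\frac z{\mathcal L},\frac{z'}{\mathcal L}\Bigr)\hat F(z)\hat F(z')\,dz\,dz' .\tag{5.5}$$
Move both lines to real part $2R$. No pole is crossed, since $|\alpha'|,|\beta'|\le3R/2$.

On the new lines, (2.1) and $|\alpha'+\beta'|\ge R$ give $\mathcal Z\ll\mathcal L^4$. By the rapid decay of $\hat F$, we may restrict to $|z|,|z'|\le\mathcal L^{1/2}$ with error $o(1)$. In that range, (5.4) and the simple pole of $Z$ give
$$\mathcal Z=\frac{(\alpha'+z')(\beta'+z)}{(\alpha'+\beta')(z+z')}\,\bigl(1+O(\mathcal L^{-1/2})\bigr).$$

Extend the integrals back to the full lines and write $(z+z')^{-1}=\int_0^\infty e^{-(z+z')y}\,dy$. Up to $o(1)$, the expression (5.5) equals
$$\frac1{\alpha'+\beta'}\int_0^\infty(\alpha'F-F')(\beta'F-F')\,dy=\frac12+\frac{\Theta}{\alpha'+\beta'} .$$
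Here we used $\alpha'\beta'=\alpha\beta$ and $F(0)=1$.

Adding the two values of $(u',v')$ and averaging over $t$ gives
$$I(\alpha,\beta)=\Bigl(\frac12+\frac\Theta{\alpha+\beta}\Bigr)+e^{-\alpha-\beta}\Bigl(\frac12-\frac\Theta{\alpha+\beta}\Bigr)+o(1).$$
This is (5.1). It proves Proposition 7(b) and completes the proof of Theorem 1. ∎
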